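# Necessary and sufficient conditions for the central limit theorem for U-statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The laws whose sample means are asymptotically normal were characterized in the 1930s. For U-statistics, the corresponding converse has been available only for completely degenerate kernels under the classical norming. We solve the domain of attraction problem for every limit law with finite variance, for kernels of any order, with arbitrary centering and norming and no integrability assumption. The criterion consists of three conditions on an explicit truncation of the kernel, together with the convergence of a Wiener–Itô integral. The last requirement is automatic for the root-$n$ central limit theorem. We show that the norming must be $n^{-r/2}$ times a slowly varying function for an integer $r$, and that the limit has moments of all orders. The integer $r$ can differ from the usual order of degeneracy: an integrable, completely degenerate kernel can have a nontrivial normal limit at rate $\sqrt n$. Finally, one jackknife confidence interval is asymptotically exact for every asymptotically normal U-statistic.

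## 1. Introduction

### 1.1. Motivation

Many rank tests, measures of dependence and kernel estimators are U-statistics, and inference for them rests on a limit theorem. Let $X_1,X_2,\ldots$ be i.i.d. with law $P$ on a measurable space $\mathcal X$. For a measurable symmetric function $h:\mathcal X^m\to\mathbb R$, put
$$U_n=\binom nm^{-1}\sum_{i_1<\cdots<i_m\le n}h(X_{i_1},\ldots,X_{i_m}).$$
The *domain of attraction problem* asks for which $h$, $P$ and constants $\theta_n\in\mathbb R$, $a_n>0$ we have
$$T_n:=\frac{U_n-\theta_n}{a_n}\xrightarrow{d}Z. \tag{1.1}$$
For $m=1$ and normal $Z$, the answer is the theorem of Lévy, Feller and Khinchin (Gnedenko and Kolmogorov, 1954). Three examples show what can happen when $m\ge2$.

- **Example 1:** Suppose that $\mathbb Eh^2<\infty$ and that the first nonzero Hoeffding projection of $h-\mathbb Eh$ has order $r$. Then $n^{r/2}(U_n-\mathbb Eh)$ converges to a Wiener–Itô integral of order $r$. The limit is normal exactly when $r=1$.
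- **Example 2:** There is a completely degenerate kernel for which $n^{m/2}(\log n)^{-1/2}U_n$ has a nontrivial normal limit (Example 3.1).
- **Example 3:** There is an integrable kernel with $\mathbb Eh(x,X_1)=0$ for every $x$, for which $\sqrt n\,U_n\xrightarrow{d}N(0,1)$ (Example 3.2). Hoeffding's variance formula gives zero here.

Outside $L^2$, therefore, the Hoeffding projections of $h$ give the wrong answer in general. They may also fail to exist. This paper identifies the quantities that decide (1.1).

### 1.2. Literature review

Most existing results give *sufficient* conditions. Example 1 is due to Hoeffding (1948), Rubin and Vitale (1980) and Dynkin and Mandelbaum (1983). Koroljuk and Borovskich (1994) lowered the moment requirements. For instance, when $m=2$ and $r=1$, a square-integrable first projection and $\mathbb E|h|^{4/3}<\infty$ suffice. Csörgő, Szyszkowicz and Wang (2008) and Nasari (2009a,b) allowed the first projection to lie in the domain of attraction of the normal law. Nasari's results require $4/3$ moments of $h$ with a logarithmic factor, and $5/3$ moments for the jackknife Studentization of Arvesen (1969). A separate line of work treats kernels that vary with $n$ and have finite fourth moments (de Jong, 1990; Döbler and Peccati, 2017, 2019).

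The closest *converse* is that of Giné and Zinn (1994). They proved that tightness of $n^{m/2}U_n$ forces $h$ to be square integrable and completely degenerate. This settles the norming $n^{-m/2}$. To our knowledge, no necessary and sufficient condition has been given for the usual root-$n$ central limit theorem, even for $m=2$.

Exact criteria are known for some other limit theorems. Zhang (1999) and Latała and Zinn (2000) characterized the strong law for nonnegative or sign-randomized kernels, the latter through a recursive truncation. Giné, Latała and Zinn (2000) proved moment inequalities for nonnegative or completely degenerate kernels. Klass and Nowicki (2000) obtained two-sided estimates for signed kernels of order two. We use the recursive viewpoint and the second moment argument of Latała and Zinn, and the combination of iterated Rosenthal and Paley–Zygmund inequalities from Giné, Latała and Zinn. Signed kernels of higher order pose an additional difficulty: truncation destroys cancellation, so it can enlarge the conditional sums that it was meant to bound.

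### 1.3. Our contributions

We make three contributions. First, we estimate the size in probability of an arbitrary U-statistic, from above and below, by one deterministic functional of its kernel. This characterizes tightness and the weak law of large numbers under every norming.

Second, we characterize (1.1) for every nonconstant $Z$ with finite variance. The conditions single out an effective order of degeneracy $r$, which determines the rate and the form of the limit. The main step is a reduction to a subsample. We truncate the kernel at sample size $n/L$ and evaluate its dominant component at sample size $n$, where the squared influence of any fixed observation has shrunk by a factor $L$. The Lindeberg-type negligibility of single observations is thus a conclusion rather than an assumption.

Third, we show that asymptotic normality alone justifies jackknife inference, with no moment condition.

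We do not characterize convergence to laws of infinite variance. For those, our results give only the tightness criterion.

### 1.4. Reference chart for main results

The table uses notation from Sections 2 and 3.

| Question | Answer | Result | Proof |
|---|---|---|---|
| Tightness and weak law | Decided by the functional $N_n$ | Theorem 2.1 | Section A |
| Possible normings | $a_n=n^{-r/2}\ell(n)$ with $r\in\{1,\ldots,m\}$ | Theorem 3.1 | Section B |
| Convergence to $Z$ of finite variance | (C1)–(C3) and $I_r(\varphi_n)\to Z$ | Theorem 3.2 | Section B |
| Root-$n$ normality | (C1)–(C3) | Corollary 3.3 | Section B |
| Studentization | Jackknife with estimated $r$ | Theorem 4.1 | Section C |

## 2. Problem set up: truncating a kernel by its sections

A *kernel of order $k$* is a real, measurable, symmetric function on $\mathcal X^k$. A kernel of order $0$ is a number. We may assume that the $\sigma$-field of $\mathcal X$ is countably generated. Throughout, $k\le m$ and $n\ge2m$. The positive constants $c$ and $C$ depend only on $m$ and may change from line to line.

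Write $[k]=\{1,\ldots,k\}$, $(n)_k=n!/(n-k)!$, $X_J=(X_j)_{j\in J}$, and
$$S_n(f)=\sum_{i_1,\ldots,i_k\in[n]\text{ distinct}}f(X_{i_1},\ldots,X_{i_k}).$$
For $x\in\mathcal X^j$, the *section* $f_x=f(x,\cdot)$ is a kernel of order $k-j$. For bounded $f$, define
$$Q_n(f)=\sum_{J\subseteq[k]}n^{2k-|J|}\,\mathbb E\Big[\big\{\mathbb E(f(X_1,\ldots,X_k)\mid X_J)\big\}^2\Big]. \tag{2.1}$$
This quantity measures the second moment of the sum of $f$ over a sample of size $n$. Fix $\delta=2^{-6m-4}$.

**Definition 2.1 (Recursive truncation).** Fix $n$. For $f$ of order $0$, put $f^*=f$, $\beta_n(f)=0$ and $N_n(f)=f^2$. Let $f$ have order $k\ge1$, and suppose that $N_n$ has been defined for lower orders. A nonempty tuple $x$ of length at most $k$ is

- *large* for $f$ if $N_n(f_x)>\delta$;
- *minimal* for $f$ if it is large and none of its nonempty proper subtuples is large;
- *clean* for $f$ if none of its nonempty subtuples, including $x$ itself, is large.

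Define
$$f^*(x)=f(x)\mathbf 1\{x\text{ is clean}\},\qquad \beta_n(f)=\sum_{\emptyset\ne J\subseteq[k]}n^{|J|}\,\mathbb P(X_J\text{ is minimal}),$$
$$N_n(f)=Q_n(f^*)+\beta_n(f).$$

The kernel $f^*$ depends on $n$. It is bounded by $\sqrt\delta$ when $k\ge1$, so all the integrals exist. Measurability follows from Fubini's theorem.

**Example 2.1 (Orders one and two).** For $k=1$, we have $f^*=f\mathbf 1\{f^2\le\delta\}$ and
$$N_n(f)=n^2(\mathbb Ef^*)^2+n\mathbb E(f^*)^2+n\mathbb P(f^2>\delta).$$
For $k=2$, let $B$ be the set of points $x$ for which this expression, applied to $f(x,\cdot)$, exceeds $\delta$. Then
$$f^*(x,y)=f(x,y)\mathbf 1\{f(x,y)^2\le\delta,\ x\notin B,\ y\notin B\},$$
$$\beta_n(f)=2nP(B)+n^2\,\mathbb P\{f(X_1,X_2)^2>\delta,\ X_1\notin B,\ X_2\notin B\}.$$

**Theorem 2.1.** *For every kernel $f$ of order at most $m$,*
$$c\min\{1,N_n(f)\}\le\mathbb E\min\{1,S_n(f)^2\}\le C\min\{1,N_n(f)\}.$$

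To apply this to (1.1), put
$$h_n=\frac{h-\theta_n}{a_n(n)_m},\qquad f_n=h_n^*,$$
so that $T_n=S_n(h_n)$. Theorem 2.1 shows that $T_n\to0$ in probability if and only if $N_n(h_n)\to0$. It also shows that $(T_n)$ is tight if and only if $\lim_{M\to\infty}\limsup_nN_n(h_n/M)=0$.

## 3. Domains of attraction

For a bounded kernel $f$ of order $m$, the Hoeffding projections are
$$\pi_jf(x_1,\ldots,x_j)=\int f\,d\big\{(\delta_{x_1}-P)\times\cdots\times(\delta_{x_j}-P)\times P^{m-j}\big\},$$
where $\delta_x$ is the point mass at $x$. Put $\Pi_jf(x)=\sum_{J\subseteq[m],|J|=j}\pi_jf(x_J)$. Then $f=\sum_{j=0}^m\Pi_jf$. The variables $S_n(\Pi_jf)$ are orthogonal, with second moments
$$w_{n,j}(f)=(n)_m^2\binom mj^2\binom nj^{-1}\mathbb E(\pi_jf)^2. \tag{3.1}$$
Our three conditions concern the discarded mass, the truncated mean and the truncated variance:
$$\text{(C1)}\ \ \beta_n(h_n)\to0;\qquad\text{(C2)}\ \ (n)_m\mathbb Ef_n\to0;\qquad\text{(C3)}\ \ \sum_{j=1}^mw_{n,j}(f_n)\to1.$$

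### 3.1. The effective order of degeneracy

Let $I_r$ denote the $r$-fold Wiener–Itô integral over $L^2(P)$, so that $\mathbb EI_r(\varphi)^2=r!\|\varphi\|_2^2$ for symmetric $\varphi$.

**Theorem 3.1.** *Conditions (C1)–(C3) hold if and only if the following holds.*

*(V) The sequence $(T_n)$ is tight, and its subsequential limits in law have mean $0$, variance $1$ and uniformly integrable squares.*

*In that case there is a unique $r\in[m]$ with the following properties.*

1. *We have $a_\nu/a_n\to t^{-r/2}$ whenever $n\to\infty$ and $\nu/n\to t\in(0,\infty)$. Thus $a_n=n^{-r/2}\ell(n)$ with $\ell$ slowly varying.*
2. *There is $\theta\in\mathbb R$ with $(\theta_n-\theta)/a_n\to0$.*
3. *We have $w_{n,r}(f_n)\to1$ and $T_n=S_n(\Pi_rf_n)+o_p(1)$.*
4. *Put $\varphi_n=\binom mrn^{m-r/2}\pi_rf_n$. Along every subsequence, $T_n$ and $I_r(\varphi_n)$ have the same limits in law.*

We call $r$ the *effective order*. Conditions (C1)–(C3) contain no Lindeberg condition and do not say which component dominates. Both features follow because one kernel is used at all sample sizes.

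### 3.2. Necessary and sufficient conditions

A nonconstant limit with finite variance can be standardized by changing $a_n$ and $\theta_n$. For $\varphi$ of order $r$ and $1\le j<r$, define the contraction $(\varphi\otimes_j\varphi)(x,y)=\int\varphi(x,z)\varphi(y,z)\,dP^j(z)$.

**Theorem 3.2.** *Let $\mathbb EZ=0$ and $\mathbb EZ^2=1$.*

1. *We have $T_n\xrightarrow{d}Z$ if and only if (C1)–(C3) hold and $I_r(\varphi_n)\xrightarrow{d}Z$. In that case $\|Z\|_p\le(p-1)^{r/2}$ for every $p\ge2$.*
2. *We have $T_n\xrightarrow{d}N(0,1)$ if and only if (C1)–(C3) hold and $\|\varphi_n\otimes_j\varphi_n\|_2\to0$ for $1\le j<r$.*

Part 1 extends a familiar dichotomy for stable laws: a limit law of normalized U-statistics either has infinite variance or has moments of all orders. At the usual rate, the contraction condition is empty.

**Corollary 3.3.** *Let $\sigma>0$. Then $\sqrt n(U_n-\theta)\xrightarrow{d}N(0,\sigma^2)$ if and only if (C1)–(C3) hold with $\theta_n=\theta$ and $a_n=\sigma/\sqrt n$. Moreover, if $\sqrt n(U_n-\theta_n)$ converges in law to a nonconstant limit with finite variance, that limit is normal.*

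### 3.3. Examples

The following examples are verified in Section D. The first shows that normal limits occur at every effective order.

**Example 3.1 (Normality at higher effective orders).** Let $P$ be uniform on $\mathbb R/\mathbb Z$, and let $\psi(t)=\operatorname{sgn}(t)|t|^{-1/2}$ for $0<|t|<1/2$. For $h(x)=\psi(x_1+\cdots+x_m)$, we have $U_n/a_n\xrightarrow{d}N(0,1)$ with $a_n^2=2m\log n\big/\binom nm$. Thus $r=m$. Averaging such a kernel of order $r$ over the $r$-subsets of $m$ arguments gives any $r\le m$.

The second shows that $\pi_rf_n$ cannot be replaced by a projection of $h$, even when $h$ is integrable.

**Example 3.2 (A degenerate kernel with effective order one).** Let $X=(s,Y)$, where $Y,s_1,s_2,\ldots$ are independent. Let $\mathbb P(Y=l)=2^{-l}$ for $l\ge1$. Let $s_k=\pm2^k$ with probability $4^{-k}/2$ each, and $s_k=0$ otherwise. Almost surely $s$ has finite support, and we restrict $\mathcal X$ accordingly.

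Let $e_1,e_2,\ldots$ be the standard basis of $\ell^2$, and put $\gamma_0=0$ and $\gamma_1=e_1$. For $k=1,2,\ldots$ in turn, let $\gamma_l$ move along the quarter circle from $e_k$ to $e_{k+1}$ in $k$ equal steps. Define $u(l)=2^l(\gamma_l-\gamma_{l-1})$ and
$$h\big((s,y),(s',y')\big)=\tfrac12\big\{\langle s,u(y')\rangle+\langle s',u(y)\rangle\big\}.$$
Then $\mathbb E|h|<\infty$ and $\mathbb Eh(x,X)=0$ for all $x$, but $\sqrt n\,U_n\xrightarrow{d}N(0,1)$.

## 4. Inference without moment conditions

Neither the truncation nor the norming has to be known in order to form a confidence interval. Let $U_n^{(-i)}$ be the U-statistic computed without $X_i$, and let
$$\hat V_n=\frac{n-1}n\sum_{i=1}^n\big(U_n^{(-i)}-U_n\big)^2.$$
Let $\hat r_n$ be the element of $[m]$ nearest to $\log_2(\hat V_{\lfloor n/2\rfloor}/\hat V_n)$, with ties and undefined values resolved arbitrarily.

**Theorem 4.1.** *Suppose that $(U_n-\theta_n)/a_n\xrightarrow{d}N(0,1)$ for some $\theta_n$ and $a_n$. Let $r$ and $\theta$ be as in Theorem 3.1. Then $\hat V_n/a_n^2\to r$ in probability, $\mathbb P(\hat r_n=r)\to1$, and*
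$$\frac{U_n-\theta}{(\hat V_n/\hat r_n)^{1/2}}\xrightarrow{d}N(0,1).$$

Hence $U_n\pm\Phi^{-1}(1-\alpha/2)(\hat V_n/\hat r_n)^{1/2}$ has limiting coverage $1-\alpha$ for each fixed pair $(h,P)$ in the domain of attraction of the normal law. The ordinary jackknife interval is asymptotically exact when $r=1$, which includes every root-$n$ case, and conservative otherwise. If $h$ is integrable, then $\theta=\mathbb Eh$ by the law of large numbers.

## Supplementary Materials

We use the Paley–Zygmund inequality and the following published results.

**(F1)** (Montgomery-Smith, 1993.) For i.i.d. vectors $Y_i$ in a Banach space,
$$\mathbb P\Big(\max_{j\le n}\Big\|\sum_{i\le j}Y_i\Big\|>t\Big)\le9\,\mathbb P\Big(\Big\|\sum_{i\le n}Y_i\Big\|>t/30\Big).$$

**(F2)** (Hypercontractivity on a slice. This follows from Lee and Yau, 1998; see Filmus et al., 2018.) Let $B$ be a uniformly random $n$-subset of $[jn]$. Every polynomial $T$ of degree at most $d$ in the indicators $\mathbf 1\{i\in B\}$ satisfies $\|T\|_4\le C(d,j)\|T\|_2$.

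**(F3)** (Rosenthal's inequality; Pinelis, 1994.) For independent centered vectors in a Hilbert space and $p\ge2$,
$$\mathbb E\Big\|\sum Y_i\Big\|^p\le C_p\Big\{\Big(\sum\mathbb E\|Y_i\|^2\Big)^{p/2}+\sum\mathbb E\|Y_i\|^p\Big\}.$$

**(F4)** (Gaussian hypercontractivity; Janson, 1997.) If $T$ is a Gaussian polynomial of degree at most $r$, or an $L^2$ limit of such polynomials, then $\|T\|_p\le(p-1)^{r/2}\|T\|_2$ for $p\ge2$.

**(F5)** (Nualart and Peccati, 2005.) Let $\varphi_n$ be symmetric with $r!\|\varphi_n\|_2^2\to1$. Then $I_r(\varphi_n)\xrightarrow{d}N(0,1)$ if and only if $\|\varphi_n\otimes_j\varphi_n\|_2\to0$ for $1\le j<r$.

## A. Proof of Theorem 2.1

In this section $n$ is fixed, and we omit it from $Q$, $\beta$ and $N$. Let $(X_i^1)_{i\le n},\ldots,(X_i^m)_{i\le n}$ be independent samples from $P$. For $f$ of order $k$, put
$$D(f)=\sum_{i\in[n]^k}f(X^1_{i_1},\ldots,X^k_{i_k}).$$
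For bounded $f$, let $\Delta(f)=\Delta_n(f)$ be the supremum of $Q(f_x)$ over all nonempty tuples $x$, with $\Delta(f)=0$ if $k=0$. Comparing terms in (2.1) gives
$$n^{|J|}\,\mathbb EQ(f_{X_J})\le Q(f),\qquad J\subseteq[k]. \tag{A.1}$$

### A.1. Moments and decoupling

**Lemma A.1.** *Let $f$ be bounded, and put $q=Q(f)$ and $\bar q=\max\{q,\Delta(f)\}$. Then*
$$2^{-m}q\le\mathbb ED(f)^2\le q,\qquad\mathbb ED(f)^4\le8^mq\bar q.$$
*For $p\ge2$ and $n'\le n$, we have $\mathbb E|S_{n'}(f)|^p\le C(m,p)\,q\,\bar q^{\,p/2-1}$. Finally, if $q>\Delta(f)$, then*
$$\mathbb P\{D(f)^2>2^{-m-1}q\}\ge2^{-5m-2}. \tag{A.2}$$

*Proof.* Group the pairs of multi-indices by the set $J$ of coordinates on which they agree. This expresses $\mathbb ED(f)^2$ as (2.1) with weights $n^{|J|}\{n(n-1)\}^{k-|J|}$, and proves the first claim.

Let $F$ be a bounded function from $\mathcal X$ to a Hilbert space $\mathcal H$. Define the linear map $\mathcal TF=(n\mathbb EF,\sqrt nF)\in\mathcal H\oplus L^2(P;\mathcal H)$. For $n'\le n$, (F3) gives
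$$\mathbb E\Big\|\sum_{i\le n'}F(X_i)\Big\|^p\le K_p\big\{\|\mathcal TF\|^p+n\mathbb E\|F\|^p\big\}. \tag{A.3}$$
We may take $K_4=4$. Indeed, put $\mu=n\|\mathbb EF\|$, $s^2=n\mathbb E\|F\|^2$ and $v=n\mathbb E\|F\|^4$. Expanding the fourth power bounds the left side by
$$\mu^4+6\mu^2s^2+3s^4+4\mu s\sqrt v+v\le4\{(\mu^2+s^2)^2+v\}.$$

Apply (A.3) conditionally to one sample at a time. Since $\mathcal T$ is linear, each resulting term is again a moment of a Hilbert-valued decoupled sum, of order one less. After $k$ steps,
$$\mathbb E|D(f)|^p\le K_p^k\sum_{J\subseteq[k]}n^{|J|}\,\mathbb E\big[Q(f_{X_J})^{p/2}\big]\le(2K_p)^kq\,\bar q^{\,p/2-1},$$
where the last step uses (A.1). The same bound holds when the $k$ samples have any sizes at most $n$.

Now assign the indices in $[n']$ independently and uniformly to classes $A_1,\ldots,A_k$. Then $S_{n'}(f)$ is $k^k$ times the average, over assignments, of the sum over $A_1\times\cdots\times A_k$. Jensen's inequality gives the bound for $S_{n'}(f)$. Finally, (A.2) is the Paley–Zygmund inequality for $D(f)^2$. ∎

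The next lemma follows the method of de la Peña and Montgomery-Smith (1995). We give a proof because $D(f)$ includes repeated indices.

**Lemma A.2.** *For every kernel $f$ and every $t>0$, $\mathbb P(|D(f)|>t)\le C\,\mathbb P(|S_n(f)|>ct)$.*

*Proof.* Write $S_B(f)$ for the sum over distinct indices from $B$. Let $j\le k$, and let $B$ be a uniformly random $n$-subset of $[jn]$. Given the observations, $S_B(f)$ is a polynomial of degree at most $k$ in the indicators of $B$. Its conditional mean is $\{(n)_k/(jn)_k\}S_{jn}(f)$, so its conditional $L^2$ norm is at least $c|S_{jn}(f)|$.

By (F2) and the Paley–Zygmund inequality, $|S_B(f)|\ge c|S_{jn}(f)|$ with conditional probability at least $c$. Since $S_B(f)$ has the law of $S_n(f)$,
$$\mathbb P(|S_{jn}(f)|>t)\le C\,\mathbb P(|S_n(f)|>ct).$$
Realize the $k$ samples as disjoint blocks $A_1,\ldots,A_k$ of $n$ indices. Inclusion–exclusion and symmetry give
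$$k!\,D(f)=\sum_{J\subseteq[k]}(-1)^{k-|J|}S_{\bigcup_{j\in J}A_j}(f).$$
A union bound completes the proof. ∎

### A.2. Properties of the truncation

Let $H(f)$ be the event that some tuple $(X^1_{i_1},\ldots,X^k_{i_k})$ is not clean for $f$. For $k=0$, this event is empty. Every large tuple contains a minimal one, so
$$\mathbb P(H(f))\le\beta(f),\qquad D(f)=D(f^*)\ \text{ outside }H(f).$$
For the same reason, for each integer $L\ge1$,
$$\mathbb P\big(f\ne f^*\text{ at some tuple with distinct indices from }[Ln]\big)\le L^m\beta(f). \tag{A.4}$$
We repeatedly use that a nonempty tuple $y$ is large for $f_x$ if and only if $(x,y)$ is large for $f$.

**Lemma A.3.** *If $\mathbb P(H(f))\le\delta$, then $\Delta(f^*)\le\kappa:=2^{m+1}$ and $\beta(f)\le2^{m+2}\,\mathbb P(H(f))$.*

*Proof.* If $x$ is not clean, then $(f^*)_x=0$. Let $x$ be clean. Every subtuple $x'$ of $x$ satisfies $\mathbb P(H(f_{x'}))\le\delta$. For empty $x'$ this is the hypothesis, and otherwise it follows from $\beta(f_{x'})\le N(f_{x'})\le\delta$.

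Outside the union of these at most $2^m$ events, every completion of $x$ by the samples is clean for $f$. There we have
$$D((f^*)_x)=D(f_x)=D((f_x)^*).$$
Since $\mathbb ED((f_x)^*)^2\le N(f_x)\le\delta$, Chebyshev's inequality gives
$$\mathbb P\{|D((f^*)_x)|>1\}\le(2^m+1)\delta<2^{-5m-2}. \tag{A.5}$$

We prove $Q((f^*)_x)\le\kappa$ by downward induction on the length of $x$. The bound for longer tuples gives $\Delta((f^*)_x)\le\kappa$, which also holds trivially at length $k$. If $Q((f^*)_x)>\kappa$, then (A.2) contradicts (A.5). This proves the first claim.

For the second, fix a nonempty $J\subseteq[k]$. Let $R$ count the $i\in[n]^J$ for which $(X^j_{i_j})_{j\in J}$ is minimal, and put $b=\mathbb ER$. In $\mathbb ER^2$, pairs agreeing in no coordinate contribute at most $b^2$, and identical pairs contribute $b$.

Consider pairs agreeing exactly on a nonempty proper subset $I\subset J$. If the first tuple is minimal, its subtuple $x_I$ is not large. If $(x_I,y)$ is minimal for $f$, then $y$ is minimal for $f_{x_I}$. Given the first tuple, the expected number of second tuples is therefore at most $\beta(f_{x_I})\le\delta$.

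Hence $\mathbb ER^2\le b^2+2b$, and $\mathbb P(H(f))\ge\mathbb P(R>0)\ge b/(b+2)$. It follows that $b\le4\,\mathbb P(H(f))$. Sum over $J$. ∎

### A.3. The two-sided estimate

For $0\le j\le k$, define
$$\mathcal M_j(f)=\max_{i_1,\ldots,i_j}\Big|\sum_{i_{j+1},\ldots,i_k}f(X^1_{i_1},\ldots,X^k_{i_k})\Big|,$$
so that $\mathcal M_0(f)=|D(f)|$. Let $j<k$, and condition on all samples except the $(j+1)$th. Then $\mathcal M_j$ is the supremum norm of a sum of $n$ i.i.d. vectors, and $\mathcal M_{j+1}$ is the largest norm of a summand. Each summand is a difference of two partial sums, so (F1) gives
$$\mathbb P(\mathcal M_{j+1}(f)>t)\le9\,\mathbb P(\mathcal M_j(f)>t/60). \tag{A.6}$$

**Lemma A.4.** *Every kernel $f$ of order $k\le m$ satisfies*
$$\min\{1,N(f)\}\le C\,\mathbb E\min\{1,D(f)^2\}. \tag{A.7}$$
*If $k\ge1$, then also*
$$\mathbb P(H(f))\le C\,\mathbb P(\mathcal M_1(f)>c). \tag{A.8}$$

*Proof.* For $k=0$, (A.7) holds with equality and $C=1$. Suppose that it holds for all orders below $k$. If $x$ is large, then $\mathbb E\min\{1,D(f_x)^2\}\ge c$. Since $\mathbb E\min\{1,D^2\}\le t^2+\mathbb P(|D|>t)$, we obtain $\mathbb P(|D(f_x)|>c)\ge c$.

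Thus, on the event that some $(X^1_{i_1},\ldots,X^j_{i_j})$ is large, $\mathcal M_j(f)>c$ has probability at least $c$ given the first $j$ samples. By symmetry of $f$,
$$\mathbb P(H(f))\le C\sum_{j=1}^k\mathbb P(\mathcal M_j(f)>c).$$
Now (A.6) proves (A.8) for order $k$.

Put $e=\mathbb E\min\{1,D(f)^2\}$. By (A.6) and (A.8), the event $A=H(f)\cup\{|D(f)|>1\}$ has probability at most $Ce$. In proving (A.7), we may assume that $e$ is below a small constant. Lemma A.3 then gives $\beta(f)\le Ce$ and $\Delta(f^*)\le\kappa$.

With $q=Q(f^*)$, Lemma A.1 and the Cauchy–Schwarz inequality give
$$2^{-m}q\le\mathbb ED(f^*)^2\le e+\{8^mq(q+\kappa)\,\mathbb P(A)\}^{1/2}\le e+C\sqrt e\,q+C\sqrt{eq}.$$
For small $e$, this implies $q\le Ce$, which completes the induction. ∎

*Proof of Theorem 2.1.* Integrating Lemma A.2 gives $\mathbb E\min\{1,D(f)^2\}\le C\,\mathbb E\min\{1,S_n(f)^2\}$. The lower bound follows from (A.7). By (A.4) and Lemma A.1,
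$$\mathbb E\min\{1,S_n(f)^2\}\le\beta(f)+\mathbb ES_n(f^*)^2\le CN(f).$$
This proves the upper bound. ∎

## B. Proofs for Sections 3.1 and 3.2

### B.1. Three lemmas

**Lemma B.1.** *If (C1) holds and $(T_n)$ is tight, then $\mathbb P\{T_n\ne S_n(f_n)\}\to0$, and $S_n(f_n)$ is bounded in $L^p$ for every finite $p$.*

*Proof.* The first claim is (A.4). Lemma A.3 gives $\Delta_n(f_n)\le\kappa$ for large $n$. By Lemma A.2, $D(h_n)$ is tight, and hence so is $D(f_n)$. Therefore (A.2) forces $Q_n(f_n)$ to be bounded. Apply Lemma A.1. ∎

The second lemma transfers bounds from a subsample to the full sample.

**Lemma B.2.** *Let $g$ be a bounded kernel of order $m$, let $r\in[m]$, and let $2m\le\nu\le n\le L\nu$. For $0\le j\le m$ and $x\in\mathcal X^j$,*
$$Q_n((\Pi_rg)_x)\le CL^{2m-r-j}\max_{x'\subseteq x}Q_\nu(g_{x'}),$$
*where the maximum includes the empty subtuple.*

*Proof.* The conditional expectation $\mathbb E\{(\Pi_rg)_x\mid X_J\}$ vanishes unless $j+|J|\ge r$. Every nonzero term of $Q_n((\Pi_rg)_x)$ thus has exponent $2(m-j)-|J|\le2m-r-j$. Hence
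$$Q_n((\Pi_rg)_x)\le L^{2m-r-j}Q_\nu((\Pi_rg)_x).$$
The same conditional expectation is a signed sum of at most $C$ functions $\mathbb E(g_{x'}\mid X_{J'})$, with $x'\subseteq x$ and $J'\subseteq J$. Its weight $\nu^{2(m-j)-|J|}$ is no larger than the weight of each of these functions in $Q_\nu(g_{x'})$. ∎

The third is an invariance principle in the manner of Rotar' (1979) and Mossel, O'Donnell and Oleszkiewicz (2010). Write $\mathbb E_i$ for integration over $X_i$ alone.

**Lemma B.3.** *Let $r\in[m]$, and let $\chi_n$ be bounded kernels of order $m$ with*
$$\Pi_r\chi_n=\chi_n,\qquad Q_n(\chi_n)=O(1),\qquad\Delta_n(\chi_n)\to0. \tag{B.1}$$
*Put $W=S_n(\chi_n)$ and $R_i=W-\mathbb E_iW$. Then $W$ is bounded in $L^p$ for every finite $p$, and $\sum_i\mathbb ER_i^4\to0$. Along every subsequence, $W$ has the same limits in law as $I_r\big(\binom mrn^{m-r/2}\pi_r\chi_n\big)$.*

*Proof.* Lemma A.1 bounds the moments of $W$. The terms of $W$ containing $X_1$ add up to $m$ times the sum of the section $(\chi_n)_{X_1}$ over the other observations. Lemma A.1 and (A.1) therefore give
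$$\sum_i\mathbb ER_i^2=O(1),\qquad\sum_i\mathbb ER_i^4=O(\Delta_n(\chi_n)).$$

We have $W=S_n(\psi_n)$, where $\psi_n=\binom mr\{(n)_m/(n)_r\}\pi_r\chi_n$ is completely degenerate of order $r$. Suppose first that $\psi_n$ is measurable with respect to the product of a finite partition of $\mathcal X$. Then $W=F(\xi_1,\ldots,\xi_n)$, where $\xi_i$ is a vector of centered orthonormal functions of $X_i$. The polynomial $F$ has degree $r$ and is affine in each vector.

Replace the $\xi_i$ one at a time by independent standard Gaussian vectors $G_i$. Let $\tilde R_i$ be the part of $F$ involving its $i$th argument, after any set of replacements. Condition on the vectors that have not been replaced. The conditional second moments of $\tilde R_i$ and $R_i$ are equal, because $F$ is affine in each vector. By (F4) and Jensen's inequality,
$$\mathbb E\tilde R_i^2=\mathbb ER_i^2,\qquad\mathbb E\tilde R_i^4\le9^r\,\mathbb ER_i^4.$$

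Let $u$ be bounded with three bounded derivatives. In each replacement, the Taylor terms of order at most two have equal expectations. Bounding third moments by the Cauchy–Schwarz inequality gives
$$|\mathbb Eu(W)-\mathbb Eu(F(G))|\le C\|u'''\|_\infty\Big(\sum_i\mathbb ER_i^2\Big)^{1/2}\Big(\sum_i\mathbb ER_i^4\Big)^{1/2}. \tag{B.2}$$

Equip $[n]\times\mathcal X$ with the product of counting measure and $P$. Then $F(G)$ is the Wiener–Itô integral of $\psi_n(x_1,\ldots,x_r)\mathbf 1\{i_1,\ldots,i_r\text{ distinct}\}$ on this space. With this description, (B.2) extends to general $\psi_n$: for fixed $n$, approximate $\psi_n$ in $L^4$ by its conditional expectations on finite product partitions.

Removing the indicator changes the integral by a variable with second moment $r!\{n^r-(n)_r\}\|\psi_n\|_2^2=O(1/n)$. The resulting integral has the law of $I_r(n^{r/2}\psi_n)$. Since the right side of (B.2) tends to zero and $(n)_m/(n)_r\sim n^{m-r}$, the lemma follows. ∎

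### B.2. Proof of Theorem 3.1

Assume (C1)–(C3). By (A.4), $(T_n)$ is tight, and Lemma B.1 then gives (V). For the rest of the proof, assume (V).

**Step 1: a truncation that preserves the variance.** For $M\ge1$, put
$$g_{n,M}=M(h_n/M)^*,\qquad b(M)=\limsup_n\beta_n(h_n/M).$$
By (A.8), (A.6) and Lemma A.2,
$$\mathbb P(H(h_n/M))\le C\,\mathbb P(|T_n|>cM).$$
By (V), the limit superior in $n$ of the right side is $o(M^{-2})$ as $M\to\infty$. Lemma A.3 therefore gives $b(M)=o(M^{-2})$.

Also, $\limsup_n\mathbb E\min\{M^2,T_n^2\}\le1$, so Theorem 2.1 gives $N_n(h_n/M)\le CM^{-2}$ for large $M$ and $n$. Using Lemmas A.3 and A.1, for each large $M$ and all sufficiently large $n$ we have
$$Q_n(g_{n,M})\le C,\qquad\Delta_n(g_{n,M})\le\kappa M^2,\qquad\mathbb ES_n(g_{n,M})^4\le CM^2. \tag{B.3}$$

For $t>0$, split according to whether $S_n(g_{n,M})\ne T_n$ and whether $|S_n(g_{n,M})|>t$. This gives
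$$\mathbb ES_n(g_{n,M})^2\le\mathbb E\min\{T_n^2,t^2\}+CM^2t^{-2}+\{CM^2\beta_n(h_n/M)\}^{1/2}.$$
Letting $n\to\infty$ and then $t\to\infty$, we obtain
$$\limsup_n\mathbb ES_n(g_{n,M})^2\le1+\{CM^2b(M)\}^{1/2}.$$

Choose $M_n\to\infty$ so slowly that $\beta_n(h_n/M_n)\to0$ and that $g_n:=g_{n,M_n}$ satisfies $\limsup_n\mathbb ES_n(g_n)^2\le1$. The sequences $S_n(g_n)$ and $T_n$ have the same subsequential limits, and each has second moment $1$. Hence the variables $S_n(g_n)^2$ are uniformly integrable. In particular,
$$w_{n,0}(g_n)\to0,\qquad\sum_{j=1}^mw_{n,j}(g_n)\to1. \tag{B.4}$$

The variables $S_n(g_n)$ and $S_n(g_{n,M})$ differ with probability at most $b(M)+o(1)$. On that event, use uniform integrability for the first and (B.3) for the second. We obtain
$$\eta(M):=\limsup_n\|S_n(g_n-g_{n,M})\|_2\to0\qquad\text{as }M\to\infty. \tag{B.5}$$

**Step 2: comparison of sample sizes.** Fix an integer $L\ge1$. We claim that, uniformly over $n\le\nu\le Ln$,
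$$\frac{\theta_\nu-\theta_n}{a_n}=o(1),\qquad\frac{a_\nu^2}{a_n^2}=\sum_{j=1}^mw_{n,j}(g_n)\Big(\frac n\nu\Big)^j+o(1). \tag{B.6}$$

Take any sequence $\nu=\nu_n$ in this range, and put $Y_n=\{(n)_m/(\nu)_m\}S_\nu(g_n)$. This is an average of copies of $S_n(g_n)$, one for each $n$-subset of $[\nu]$. Hence the variables $Y_n^2$ are uniformly integrable, and $\mathbb EY_n\to0$. By (3.1), $\operatorname{Var}Y_n$ equals the sum in (B.6) up to $o(1)$.

By (A.4), with probability tending to one,
$$Y_n=\frac{a_\nu}{a_n}T_\nu+\frac{\theta_\nu-\theta_n}{a_n}.$$
Pass to a subsequence along which $Y_n$ and $T_\nu$ converge in law. The limit of $T_\nu$ is nonconstant, so the two coefficients are bounded, by the convergence of types theorem. Comparing means and variances in the limit proves (B.6).

**Step 3: one component dominates.** Put $\rho_n=a_{2n}^2/a_n^2$ and $\mathcal G=\{2^{-1},\ldots,2^{-m}\}$. Let $\zeta_n$ take the value $2^{-j}$ with probability proportional to $w_{n,j}(g_n)$, for $j\in[m]$. Taking $\nu=2n$ and $\nu=4n$ in (B.6) gives
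$$\rho_n=\mathbb E\zeta_n+o(1),\qquad\rho_n\rho_{2n}=\mathbb E\zeta_n^2+o(1).$$
Therefore
$$\rho_{2n}-\rho_n=\frac{\operatorname{Var}\zeta_n}{\mathbb E\zeta_n}+o(1)\ge\operatorname{dist}(\rho_n,\mathcal G)^2+o(1). \tag{B.7}$$

Fix $y\notin\mathcal G$, and put $d=\operatorname{dist}(y,\mathcal G)/2$. If $\rho_n\ge y+d$, then $\rho_{2n}\ge y+d+o(1)$. If $y\le\rho_n<y+d$, then $\rho_{2n}\ge y+d^2+o(1)$. So for large $n$, $\rho_n\ge y$ implies $\rho_{2n}\ge y$.

The bounded sequence $(\rho_{2^s})$ thus crosses each level outside $\mathcal G$ only finitely often, and so it converges. By (B.7), its limit is $2^{-r}$ for some $r\in[m]$, and $\operatorname{Var}\zeta_{2^s}\to0$. Hence $w_{2^s,r}(g_{2^s})\to1$.

Now (B.6) gives $a_\nu^2/a_{2^s}^2=(2^s/\nu)^r+o(1)$ uniformly over $2^s\le\nu\le L2^s$, for every $L$. This proves property 1 and the uniqueness of $r$. In particular, $\rho_n\to2^{-r}$ along all integers, and (B.7) yields
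$$w_{n,r}(g_n)\to1,\qquad w_{n,j}(g_n)\to0\quad(0\le j\le m,\ j\ne r). \tag{B.8}$$

Fix $\varepsilon>0$. For large $n$, we have $a_{2n}\le3a_n/4$, and $|\theta_\nu-\theta_n|\le\varepsilon a_n$ for $n\le\nu\le2n$. Summing over successive doublings gives $|\theta_\nu-\theta_n|\le4\varepsilon a_n$ for all $\nu\ge n$. Since $a_n\to0$, property 2 follows.

**Step 4: reduction to a subsample.** We construct kernels $\chi_n$ satisfying (B.1) and
$$T_n-S_n(\chi_n)\to0\quad\text{in probability}. \tag{B.9}$$

Fix a large $M$ and an integer $L\ge1$. Put
$$\nu=\lceil n/L\rceil,\qquad\lambda_n=\frac{a_\nu(\nu)_m}{a_n(n)_m},\qquad\chi=\lambda_n\Pi_rg_{\nu,M}.$$
Property 1 gives $\lambda_n^2\to L^{r-2m}$. Lemma B.2 and (B.3) show that, for large $n$,
$$Q_n(\chi)\le C,\qquad\Delta_n(\chi)\le CM^2/L, \tag{B.10}$$
with $C$ independent of $M$ and $L$.

By (A.4) at sample size $\nu$ and property 2, we have $T_n=\lambda_nS_n(g_\nu)+o_p(1)$. By (3.1), uniformly over bounded kernels $g$,
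$$\lambda_n^2w_{n,j}(g)=\{L^{r-j}+o(1)\}\,w_{\nu,j}(g).$$
Consequently,
$$\|\lambda_nS_n(g_\nu)-S_n(\chi)\|_2^2=\sum_{j\ne r}\{L^{r-j}+o(1)\}w_{\nu,j}(g_\nu)+\{1+o(1)\}w_{\nu,r}(g_\nu-g_{\nu,M}).$$
By (B.8) and (B.5), the limit superior is at most $\eta(M)^2$, whatever the value of $L$.

Choose $M$ to make $\eta(M)$ small, and then choose $L$ to make the second bound in (B.10) small. A diagonal sequence gives (B.1) and (B.9).

**Step 5: return to the explicit truncation.** By (B.9), Lemma A.2 and (A.6), $\mathcal M_1(h_n-\chi_n)\to0$ in probability. Lemma A.1 and (A.1), applied to the sections of $\chi_n$, give
$$\mathbb E\mathcal M_1(\chi_n)^4\le8^mn\,\mathbb EQ_n((\chi_n)_{X_1})\,\Delta_n(\chi_n)\le8^mQ_n(\chi_n)\Delta_n(\chi_n)\to0.$$
Thus $\mathcal M_1(h_n)\to0$ in probability. Now (A.8) and Lemma A.3 give (C1). Lemma B.1 and (V) then give (C2) and (C3).

The variables $S_n(f_n-\chi_n)$ tend to zero in probability and are bounded in $L^4$. Hence
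$$\|S_n(f_n-\chi_n)\|_2\to0. \tag{B.11}$$
Orthogonality of the Hoeffding components gives property 3. By (3.1), it also gives $\|\varphi_n-\binom mrn^{m-r/2}\pi_r\chi_n\|_2\to0$. Property 4 follows from Lemma B.3. ∎

### B.3. Proofs of Theorem 3.2 and Corollary 3.3

Convergence to $Z$ implies (V). The equivalence in part 1 therefore follows from Theorem 3.1. Property 3 gives $r!\|\varphi_n\|_2^2\to1$, so the moment bound follows from (F4) and Fatou's lemma. Part 2 follows from (F5).

If $a_n$ is a constant multiple of $n^{-1/2}$, property 1 forces $r=1$. Then $I_1(\varphi_n)$ is centered normal with variance tending to $1$. This proves both claims of Corollary 3.3. ∎

## C. Proof of Theorem 4.1

Let $J_n(f)$ be the jackknife variance estimator for the kernel $(n)_mf$. By (C1) and (A.4), $\hat V_n/a_n^2=J_n(f_n)$ with probability tending to one. The map $f\mapsto J_n(f)^{1/2}$ is a seminorm. The reverse martingale property of U-statistics and (3.1) give
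$$\mathbb EJ_n(f)=(n-1)\sum_{j=1}^m\frac j{n-j}\,w_{n,j}(f)\le2m\,\mathbb ES_n(f)^2.$$
By (B.11), it suffices to prove that $J_n(\chi_n)\to r$ in probability.

Take $W$ and $R_i$ from Lemma B.3. Then $\sum_iR_i=rW$, and the $i$th leave-one-out statistic is $n(W-R_i)/(n-r)$. Thus
$$J_n(\chi_n)=\frac{n(n-1)}{(n-r)^2}\Big(\sum_iR_i^2-\frac{r^2W^2}n\Big).$$
Write $\sum_iR_i^2=\Gamma+\Xi/2$, where
$$\Gamma=\frac12\sum_i(R_i^2+\mathbb E_iR_i^2),\qquad\Xi=\sum_i(R_i^2-\mathbb E_iR_i^2).$$
We treat these terms with the spectral argument of Ledoux (2012) and an exchangeable pair, as in Döbler and Peccati (2017).

The operator $\mathcal L=\sum_i(\mathrm{Id}-\mathbb E_i)$ multiplies a Hoeffding component of order $j$ by $j$. Both $W^2$ and $\Xi$ have components of order at most $2r$. Hence $\sum_i\|\Xi-\mathbb E_i\Xi\|_2^2=\mathbb E(\Xi\,\mathcal L\Xi)\le2r\,\mathbb E\Xi^2$, and
$$\mathbb E\Xi^2=\sum_i\mathbb E\{R_i^2(\Xi-\mathbb E_i\Xi)\}\le\Big(\sum_i\mathbb ER_i^4\Big)^{1/2}(2r\,\mathbb E\Xi^2)^{1/2}.$$
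By Lemma B.3, $\Xi\to0$ in $L^2$.

Next, $W^2-\mathbb E_iW^2=2WR_i-R_i^2-\mathbb E_iR_i^2$. Summing over $i$ gives $\Gamma=(r-\mathcal L/2)W^2$. The multipliers $r-j/2$ lie in $[0,r]$, so
$$\operatorname{Var}\Gamma\le r\operatorname{Cov}(W^2,\Gamma). \tag{C.1}$$

Let $W_i'$ be $W$ with $X_i$ resampled, and put $\nabla_i=W-W_i'$. Exchangeability of $(W,W_i')$ gives
$$\mathbb E(W^3R_i)=\tfrac12\mathbb E\{(W^3-W_i'^3)\nabla_i\}=\tfrac32\mathbb E(W^2\nabla_i^2)-\tfrac14\mathbb E\nabla_i^4.$$
Since $\mathbb E(\nabla_i^2\mid X_1,\ldots,X_n)=R_i^2+\mathbb E_iR_i^2$, summing yields
$$r\,\mathbb EW^4=3\,\mathbb E(W^2\Gamma)-\tfrac14\sum_i\mathbb E\nabla_i^4.$$
The last sum is at most $16\sum_i\mathbb ER_i^4$, which tends to zero.

By (B.9), $W\xrightarrow{d}N(0,1)$, and its moments converge by Lemma B.3. Thus $\mathbb E(W^2\Gamma)\to r$ and $\mathbb E\Gamma=r\,\mathbb EW^2\to r$. By (C.1), $\Gamma\to r$ in $L^2$. This proves that $\hat V_n/a_n^2\to r$ in probability.

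Property 1 of Theorem 3.1 now gives $\hat V_{\lfloor n/2\rfloor}/\hat V_n\to2^r$ in probability, so $\mathbb P(\hat r_n=r)\to1$. Property 2 and Slutsky's lemma complete the proof. ∎

## D. Verification of the examples

**Example 3.1.** Put $\tau_n^2=n^m\sqrt{\log n}$ and $\psi_n=\psi\mathbf 1\{|\psi|\le\tau_n\}$. Since $P(|\psi|>\tau_n)=2\tau_n^{-2}=o(n^{-m})$, we may replace $\psi$ by $\psi_n$. We have $\int\psi_n=0$ and $\|\psi_n\|_2^2\sim2m\log n$.

The kernel $\chi_n(x)=\psi_n(x_1+\cdots+x_m)/\{a_n(n)_m\}$ is completely degenerate, and $a_n^2(n)_m^2\asymp n^m\log n$. Hence
$$\mathbb ES_n(\chi_n)^2\to1,\qquad Q_n(\chi_n)=O(1),\qquad\Delta_n(\chi_n)=O((\log n)^{-1/2}).$$
Write $n^{m/2}\chi_n(x)=\sum_kc_ke^{2\pi\mathrm ik(x_1+\cdots+x_m)}$. Then $\sum_k|c_k|^2=O(1)$ and $\max_k|c_k|^2\le C\|\psi\|_1^2/\log n$. Every contraction has squared norm $\sum_k|c_k|^4$, which tends to zero. Lemma B.3 and (F5) give the normal limit.

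**Example 3.2.** Each coordinate of $\gamma_l$ rises from $0$ to $1$ and then returns to $0$. Therefore $\mathbb E|u_k(Y)|=2$ and $\mathbb Eu_k(Y)=0$. Since $\mathbb E|s_k|=2^{-k}$ and $\mathbb Es_k=0$, the kernel is integrable and completely degenerate.

Because $\|\gamma_l-\gamma_{l-1}\|\to0$,
$$\mathbb E\big[\|u(Y)\|^2\mathbf 1\{Y\le L\}\big]=\sum_{l\le L}2^l\|\gamma_l-\gamma_{l-1}\|^2=o(2^L).$$
Choose $l_n=O(\log n)$ with $n2^{-l_n}\to0$, the convergence being so slow that this sum is $o(n)$ at $L=l_n$. With probability tending to one, all of $Y_1,\ldots,Y_n$ are at most $l_n$. So we may replace $u(Y)$ by $u(Y)\mathbf 1\{Y\le l_n\}$, which has mean $\gamma_{l_n}$.

Write $X_i=(s^{(i)},Y_i)$. The resulting statistic is $n^{-1}\sum_i\langle s^{(i)},\gamma_{l_n}\rangle$ plus a completely degenerate U-statistic whose kernel has second moment $o(n)$. The latter has variance $o(1/n)$.

The summands $\langle s^{(i)},\gamma_{l_n}\rangle$ have mean $0$ and variance $1$. The vector $\gamma_{l_n}$ is supported on two coordinates of index $O(\sqrt{l_n})$, so the summands are bounded by $2^{O(\sqrt{\log n})}=o(\sqrt n)$. Lindeberg's theorem gives $\sqrt n\,U_n\xrightarrow{d}N(0,1)$.

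## References

- Arvesen, J. N. (1969). Jackknifing U-statistics. *Ann. Math. Statist.* 40.
- Csörgő, M., Szyszkowicz, B. and Wang, Q. (2008). Asymptotics of Studentized U-type processes for changepoint problems. *Acta Math. Hungar.* 121.
- de Jong, P. (1990). A central limit theorem for generalized multilinear forms. *J. Multivariate Anal.* 34.
- de la Peña, V. H. and Montgomery-Smith, S. J. (1995). Decoupling inequalities for the tail probabilities of multivariate U-statistics. *Ann. Probab.* 23.
- Döbler, C. and Peccati, G. (2017). Quantitative de Jong theorems in any dimension. *Electron. J. Probab.* 22.
- Döbler, C. and Peccati, G. (2019). Quantitative CLTs for symmetric U-statistics using contractions. *Electron. J. Probab.* 24.
- Dynkin, E. B. and Mandelbaum, A. (1983). Symmetric statistics, Poisson point processes, and multiple Wiener integrals. *Ann. Statist.* 11.
- Filmus, Y., Kindler, G., Mossel, E. and Wimmer, K. (2018). Invariance principle on the slice. *ACM Trans. Comput. Theory* 10.
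- Giné, E., Latała, R. and Zinn, J. (2000). Exponential and moment inequalities for U-statistics. In *High Dimensional Probability II*. Birkhäuser.
- Giné, E. and Zinn, J. (1994). A remark on convergence in distribution of U-statistics. *Ann. Probab.* 22.
- Gnedenko, B. V. and Kolmogorov, A. N. (1954). *Limit Distributions for Sums of Independent Random Variables*. Addison-Wesley.
- Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. *Ann. Math. Statist.* 19.
- Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge University Press.
- Klass, M. J. and Nowicki, K. (2000). A symmetrization–desymmetrization procedure for uniformly good approximation of expectations involving arbitrary sums of generalized U-statistics. *Ann. Probab.* 28.
- Koroljuk, V. S. and Borovskich, Yu. V. (1994). *Theory of U-Statistics*. Kluwer.
- Latała, R. and Zinn, J. (2000). Necessary and sufficient conditions for the strong law of large numbers for U-statistics. *Ann. Probab.* 28.
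- Ledoux, M. (2012). Chaos of a Markov operator and the fourth moment condition. *Ann. Probab.* 40.
- Lee, T.-Y. and Yau, H.-T. (1998). Logarithmic Sobolev inequality for some models of random walks. *Ann. Probab.* 26.
- Montgomery-Smith, S. J. (1993). Comparison of sums of independent identically distributed random vectors. *Probab. Math. Statist.* 14.
- Mossel, E., O'Donnell, R. and Oleszkiewicz, K. (2010). Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.* 171.
- Nasari, M. M. (2009a). On weak approximation of U-statistics. arXiv:0901.2343.
- Nasari, M. M. (2009b). Studentized processes of U-statistics. arXiv:0906.5101.
- Nualart, D. and Peccati, G. (2005). Central limit theorems for sequences of multiple stochastic integrals. *Ann. Probab.* 33.
- Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22.
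- Rotar', V. I. (1979). Limit theorems for polylinear forms. *J. Multivariate Anal.* 9.
- Rubin, H. and Vitale, R. A. (1980). Asymptotic distribution of symmetric statistics. *Ann. Statist.* 8.
- Zhang, C.-H. (1999). Sub-Bernoulli functions, moment inequalities and strong laws for nonnegative and symmetrized U-statistics. *Ann. Probab.* 27.
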